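\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[left=1in,right=1in,top=1in,bottom=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\K{\mathbb{K}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\O{\mathcal{O}}
\def\Com{\mathrm{Com}}
\def\Lie{\mathrm{Lie}}
\def\gr{\operatorname{gr}}
\def\ab{\mathrm{ab}}

\begin{document}

\title{The Functional Equations of Topological Operads}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Milnor--Moore theorem for operads. Up to filtration, the rational homology of
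any operad of spaces with contractible spaces of nullary and unary operations is built from
the commutative operad, a free operad, and the enveloping operads of two graded Lie algebras.
Consequently, its Poincar\'e series satisfies an explicit functional equation. For operads of
simply connected spaces we determine exactly which series occur. We also show that the Betti
numbers of such an operad either are trivial or grow factorially, and that the little cubes
operads are the smallest ones with a non-acyclic space of binary operations.

\vspace{10pt}
\noindent
MSC: 18M70, 18M75 (55P48, 55P62, 16T05)
\end{abstract}

\section*{Introduction}

A theorem of H.~Hopf~\cite{Hopf} says that the Poincar\'e series of a connected $H$-space of
finite type is a product of factors $1+t^{2i+1}$ and $(1-t^{2i})^{-1}$. Every such product
occurs. For loop spaces, J.~Milnor and J.~Moore~\cite{MM} explained this by showing that the
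rational homology is the enveloping algebra of a Lie algebra. The purpose of this paper is to
prove the corresponding theorems for operads.

Our point of departure is the work of V.~Minasian~\cite{Min}, who models functors on solutions
of functional equations in one variable. He matches the functions
$$f_n(x)=\Big(1-\frac{x}{2^{n-1}}\Big)^{-2^{n-1}}-1,$$
which run from $\frac{x}{1-x}$ to $e^x-1$, with the homology of the little $n$-cubes operads,
the number $1/2$ standing for suspension. This raises two questions. Which functions come from
operads of spaces? And what is special about the $f_n$?

Let $\O$ be an operad of spaces with $\O(0)$ and $\O(1)$ contractible and with rational homology
of finite type. We record suspension by a variable $t$, and put
$$f_\O(x)=\sum_{n\geq 1}\sum_{d\geq 0}\dim H_d(\O(n);\Q)\,t^d\,\frac{x^n}{n!}.$$
Given non-negative integers $a_{i,d}$ and $b_{i,d}$, for $i\geq 1$ and $d\geq 0$, form two
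products of Hopf's type:
\begin{equation}\label{eq:u}
u_+=\frac{\prod_{d\ \mathrm{odd}}(1+t^dz^i)^{a_{i,d}}}{\prod_{d\ \mathrm{even}}(1-t^dz^i)^{a_{i,d}}},
\qquad
u_-=\frac{\prod_{d+i\ \mathrm{odd}}(1+t^dz^i)^{b_{i,d}}}{\prod_{d+i\ \mathrm{even}}(1-t^dz^i)^{b_{i,d}}}.
\end{equation}
We prove that, for a suitable choice of these integers, $f=f_\O$ is the solution of
\begin{equation}\label{eq:main}
x=\sum_{i\geq 0}c_i(t)\,\frac{\big(\log(1+f)\big)^{i+1}}{(i+1)!},
\qquad\text{where}\qquad
\sum_{i\geq 0}c_i(t)z^i=\frac1{u_+}+\frac1{u_-}-1 .
\end{equation}
Conversely, every choice of integers supported in degrees $d\geq 2$ comes from an operad of
simply connected spaces (Theorem~\ref{thm:main}). This answers the first question.

The equation reflects a structure theorem (Proposition~\ref{prop:gr} and Theorem~\ref{thm:MM}).
After passing to an associated graded object, $H_*(\O;\Q)$ is generated by a commutative product
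and by primitive operations which are derivations in each variable. Among these operations, the
symmetric ones and the antisymmetric ones form two Lie algebras under the Schouten bracket. The
theorem says that, apart from the Leibniz rule, the multiplication tables of these two Lie
algebras are the \emph{only} relations. Operations of any other symmetry type are free.

As for the second question, the $f_n$ are the minimal solutions. If $\O(2)$ is not rationally
acyclic, then the total Betti number of $\O(n)$ is at least $n!$. Equality for all $n$ forces
the homology to be that of a little cubes operad (Corollary~\ref{cor:cubes}). There is a similar
bound when the first non-acyclic space is $\O(k)$. For $k=3$ it is attained by the real moduli
spaces of stable rational curves (Theorem~\ref{thm:min} and Example~\ref{ex:min}).

The closest general result known to us is due to M.~Livernet and F.~Patras~\cite{LP}; see
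also~\cite{Holt}. They show that a Hopf operad with an associative product is the twisted
enveloping algebra of a suboperad of primitives. This accounts for the logarithm
in~\eqref{eq:main}, but does not say what the suboperad can be. We determine it up to filtration,
and show that all of its relations and higher syzygies are symmetric or antisymmetric
(Corollary~\ref{cor:syz}).

Some individual cases have been studied in detail. The Hopf operads generated by one bracket
subject to a Jacobi identity are treated by A.~Khoroshkin~\cite{Kh}, following P.~Hanlon and
M.~Wachs~\cite{HW} and P.~Etingof, A.~Henriques, J.~Kamnitzer and E.~Rains~\cite{EHKR}. Two
compatible binary brackets are treated in~\cite{DK,BDK}. In our terms, these are the cases of a
single abelian Lie algebra of dimension one or two.

Our main tool is an analogue of the Dynkin operator. It is assembled from operators of the kind
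studied for Hopf algebras in~\cite{PR}, one for each ordered pair of inputs. Two Lie algebras
appear for the same reason that the fifteen puzzle has two classes of positions. The operator
projects onto iterated Schouten brackets, which may be compared with M.~Markl's
theorem~\cite{Markl} that stable natural operators on vector fields are iterated Lie brackets.
The filtration by powers of an augmentation ideal is borrowed from D.~Quillen~\cite{Qu}.

The paper is organized as follows. In Section 1 we recall Hopf operads and reduce to those of
Poisson type. Section 2 discusses the Schouten bracket, and Section 3 constructs the Dynkin
operator. The structure theorem is proved in Section 4, and the functional equation is derived
in Section 5. Section 6 applies these results to spaces. In Section 7 we return to the functions
$f_n$ and the little cubes.

\section{Hopf Operads}

Throughout, $\K$ is a field of characteristic $0$ and vector spaces are non-negatively graded.
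The Koszul sign rule is understood in formulas that involve variables. A \emph{collection} $M$
assigns a graded vector space $M(S)$ to each finite set $S$, functorially in bijections. We write
$M(n)$ for its value on $\{1,\dots,n\}$. If each $M(n)$ is finite dimensional in each degree, we
say that $M$ has finite type, and define its \emph{series} by
$$f_M(x)=\sum_{n\geq1}\sum_d\dim M(n)_d\,t^d\,\frac{x^n}{n!}.$$
The composition product of collections is written $\circ$, and its unit is $X$. The unital
commutative operad $\Com$ has $\Com(S)=\K\mu_S$ for every $S$, including the empty set.
Our reference for operads is~\cite{LV}.

\begin{definition}
A \emph{reduced Hopf operad} is an operad $H$ in counital cocommutative graded coalgebras with
$H(0)=H(1)=\K$. An operad of spaces $\O$ is \emph{reduced} if $\O(0)$ and $\O(1)$ are contractible.
\end{definition}

The homology of a reduced operad of spaces is a reduced Hopf operad. The coproducts $\Delta$ of
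a Hopf operad make the tensor product of two algebras into an algebra, and the counits form a
map of operads $\epsilon:H\to\Com$. For $A\subset S$ we have a \emph{restriction}
$\rho_A:H(S)\to H(A)$, which inserts the constant $1\in H(0)$ into the inputs outside $A$.
It is \emph{proper} if $A\neq S$.

\begin{definition}
Let $G$ be a reduced Hopf operad with a given map of Hopf operads $\Com\to G$. Let $z\in G(S)$
with $|S|\geq2$. We call $z$ \emph{primitive} if $\Delta z=z\otimes\mu_S+\mu_S\otimes z$. It is a
\emph{derivation in} $\alpha\in S$ if
$$z(\dots,x_\alpha x'_\alpha,\dots)=z(\dots,x_\alpha,\dots)\,x'_\alpha+x_\alpha\,z(\dots,x'_\alpha,\dots),$$
and a \emph{multiderivation} if this holds for every $\alpha$. The collection of primitive
multiderivations is denoted by $P(G)$. We say that $G$ is \emph{of Poisson type} if it is
generated by $\Com$ and $P(G)$.
\end{definition}

Note that a multiderivation is killed by every proper restriction. A general Hopf operad need not
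contain an associative product at all, but the difficulty disappears after filtering.

\begin{proposition}\label{prop:gr}
To every reduced Hopf operad $H$ there is naturally associated a Hopf operad $H^\natural$ of
Poisson type. It is obtained by passing twice to the associated graded object of a filtration
which is finite in each arity. In particular, $H\cong H^\natural$ as collections.
\end{proposition}

\begin{proof}
Let $I=\ker\epsilon$, so that $I(0)=I(1)=0$. Let $I^p$ be the span of the composites in which at
least $p$ of the factors lie in $I$. Constants can be absorbed into the operations that receive
them, and a composite without inputs vanishes if it has a factor in $I$. Hence $I^p(n)=0$ for
$p\geq\max(n,1)$. Since $\Delta I\subset I\otimes H+H\otimes I$ and $\Delta$ is a map of operads,
$\Delta I^p\subset\sum_{i+j=p}I^i\otimes I^j$. Thus $G=\bigoplus I^p/I^{p+1}$ is a Hopf operad,
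generated by $H/I=\Com$ and $M=I/I^2$. By the counit axiom, all elements of $M$ are primitive.

Let $N(S)\subset M(S)$ consist of the elements killed by all proper restrictions. For
$\alpha\in S$, let $e_\alpha$ be the operator on $M(S)$ which sets $x_\alpha=1$ and then multiplies
by $x_\alpha$. These are commuting idempotents. Expanding $\prod_\alpha(e_\alpha+(1-e_\alpha))$
shows that $M(S)=\sum_{A\subset S}N(A)\,\mu_{S\setminus A}$. So $G$ is generated by $\Com$ and $N$.

Give $N(k)$ weight $k-1$ and $\Com$ weight $0$, and let $J^p\subset G$ be the span of the
composites of total weight at least $p$. Absorbing constants as before, we get $J^p(n)=0$ for
$p\geq\max(n,1)$. The filtration is compatible with $\Delta$ because $N$ is primitive. Put
$H^\natural=\bigoplus J^p/J^{p+1}$. For $v\in N(k)$, the element
$$v(\dots,xx',\dots)-v(\dots,x,\dots)\,x'-x\,v(\dots,x',\dots)\in M(k+1)$$
vanishes when any one variable is set equal to $1$. It therefore lies in $N(k+1)\subset J^k$.
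So the class of $v$ in $J^{k-1}/J^k$ is a primitive multiderivation. These classes and $\Com$
generate $H^\natural$. The last assertion follows from Maschke's theorem.
\end{proof}

\section{Multiderivations and the Schouten Bracket}

Let $P$ be a collection concentrated in arities $\geq2$, and let $F(P)$ be the free operad on it.
If $A$ is an $F(P)$-algebra, the operations of $P$ extend uniquely to multiderivations of the
symmetric algebra on $A$. Consequently, the operad of unital commutative algebras on which $P$
acts by multiderivations has underlying collection $\Com\circ F(P)$. It is a Hopf operad in which
$P$ is primitive.

Let $R\subset F(P)$ be a subcollection consisting of multiderivations, and put $L=F(P)/(R)$. We
call such a quotient \emph{admissible}. A multiderivation of a symmetric algebra which vanishes on
the generators is zero. So the same argument shows that the quotient of $\Com\circ F(P)$ by $R$
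is $\Com\circ L$. If $R$ is primitive, this is again a Hopf operad.

The operad $F(P)$ is spanned by trees with vertices decorated by $P$. We draw the root at the top.
Following the path from the root to a leaf $\alpha$, we write a tree as a word
$$T=D_1D_2\cdots D_r\,x_\alpha .$$
Each \emph{letter} $D_i$ consists of a vertex on the path together with the subtrees attached to
its other inputs. The leaves of these subtrees form its \emph{support}, which is not empty. Every
letter acts as a derivation.

For $z\in L(S)$ and $\alpha\in S$, the Leibniz rule gives an expansion
$$z(\dots,x_\alpha x'_\alpha,\dots)=\sum_{A\sqcup B=S\setminus\alpha}z_A(x_\alpha)\,z_B(x'_\alpha)$$
in $\Com\circ L$. Here $z_A\otimes z_B$ is shorthand for an element $\delta_{A,B}\,z$ of
$L(A\sqcup\alpha)\otimes L(B\sqcup\alpha)$. For a tree, $\delta_{A,B}$ splits the word into two
subwords with supports $A$ and $B$, and gives zero if this is impossible. Clearly $z$ is a
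derivation in $\alpha$ if and only if $\delta_{A,B}\,z=0$ whenever $A$ and $B$ are both non-empty.

\begin{lemma}\label{lem:delta}
Suppose that $R$ is primitive and $S$ is non-empty.

1) An element of $(\Com\circ L)(S)$ lies in $L(S)$ if and only if it is killed by
$(\rho_A\otimes\rho_B)\Delta$ for all decompositions $S=A\sqcup B$ into non-empty sets.

2) On $L(S)$ we have $\delta_{A,B}=(\rho_{A\sqcup\alpha}\otimes\rho_{B\sqcup\alpha})\Delta$.
\end{lemma}

\begin{proof}
The map $(\rho_A\otimes\rho_B)\Delta$ evaluates an operation in a tensor product of two free
algebras, at the inputs $x_\beta\otimes1$ for $\beta\in A$ and $1\otimes x_\beta$ for $\beta\in B$.
An element of $P$ vanishes when one argument has the form $c\otimes1$ and another has the form
$1\otimes c'$. So a tree with leaves in both $A$ and $B$ evaluates to zero, while a tree with
leaves in only one of them is computed in the corresponding factor. Now $(\Com\circ L)(S)$ is a
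sum indexed by the partitions of $S$. We have shown that $(\rho_A\otimes\rho_B)\Delta$ is the
projection onto the summands whose partition refines $\{A,B\}$. This proves 1).

For 2), use the same inputs together with $x_\alpha\otimes x_\alpha$. A letter with support in $A$
acts on the first factor, one with support in $B$ acts on the second, and any other letter acts
as zero. This is the description of $\delta_{A,B}$.
\end{proof}

Let $\chi\in\{+,-\}$ denote the trivial or the sign character of the symmetric groups. For a
collection $M$ and $k\geq2$, let $M^\chi(k)\subset M(k)$ be the subspace on which $\Sigma_k$ acts by
$\chi$. We give it \emph{weight} $k-1$, and write $p\mapsto p^\chi$ for the projection onto it.
If $M$ is an operad, $a\in M^\chi(k)$ and $b\in M^\chi(l)$, put
$$a\bullet b=\sum_\sigma\chi(\sigma)\,a\big(b(x_{\sigma(1)},\dots,x_{\sigma(l)}),x_{\sigma(l+1)},\dots,x_{\sigma(k+l-1)}\big),
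\qquad [a,b]=a\bullet b-e(a,b)\,b\bullet a .$$
The sum is over $(l,k-1)$-shuffles. The sign $e(a,b)$ is $(-1)^{|a||b|}$ for $\chi=+$, and
$(-1)^{|a||b|+(k-1)(l-1)}$ for $\chi=-$.

This is the bracket of Nijenhuis and Richardson~\cite{NR,KM}. On multiderivations it is the
\emph{Schouten bracket}, and we use that name. It makes $M^\chi$ a Lie algebra in the category of
spaces graded by degree and positive weight, with symmetry $e$. We call such an object a
\emph{$\chi$-Lie algebra}, and call $a$ \emph{odd} if $e(a,a)=-1$. For $\chi=-$, multiplying the
bracket by $(-1)^{|a|(l-1)}$ produces an ordinary Lie superalgebra~\cite{Sch}. So the classical
theorems on graded Lie algebras apply in both cases.

\begin{lemma}\label{lem:bracket}
If $a,b\in P(G)^\chi$, then $[a,b]\in P(G)^\chi$.
\end{lemma}

\begin{proof}
We may work in $\Com\circ F(P)$ with $a,b\in P^\chi$. Fix a leaf $\alpha$. The terms of $[a,b]$ in
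which $\alpha$ is attached to the root vertex are single letters. Each remaining term of
$a\bullet b$ is a word $D_aD_b\,x_\alpha$, and $b\bullet a$ contains the word $D_bD_a\,x_\alpha$ in
the same two letters. The two shuffles differ by interchanging blocks of sizes $k-1$ and $l-1$.
So these terms combine to the graded commutator of $D_a$ and $D_b$, which is a derivation. Hence
$[a,b]$ is a multiderivation.

By the Leibniz rule, $\Delta[a,b]-[a,b]\otimes\mu_S-\mu_S\otimes[a,b]$ lies in the sum of the spaces
$$P(A\sqcup\alpha)\,\mu_B\otimes P(B\sqcup\alpha)\,\mu_A,\qquad S=A\sqcup B\sqcup\alpha,\quad A,B\neq\emptyset .$$
The map $\rho_{A\sqcup\alpha}\otimes\rho_{B\sqcup\alpha}$ is injective on the corresponding summand
and zero on the others. By Lemma~\ref{lem:delta}, it sends our element to $\delta_{A,B}[a,b]=0$.
\end{proof}

\begin{lemma}\label{lem:free}
The $\chi$-Lie subalgebra of $F(P)^\chi$ generated by $P^\chi$ is free on $P^\chi$.
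\end{lemma}

\begin{proof}
Define a linear map $c$ from $\bigoplus_nF(P)(n)$ to the tensor algebra on $\bigoplus_kP(k)$. It sends
a left comb $p_1\circ_1\cdots\circ_1p_m$, with its leaves in the natural order, to
$p_1\otimes\cdots\otimes p_m$, and it kills the components of all other leaf-labelled trees. In such
a comb the leaves below any vertex form an initial segment. So only the identity shuffle
contributes to $c(a\bullet b)$, and $c(a\bullet b)=c(a)c(b)$ for all $a,b\in F(P)^\chi$. Thus $c$
carries brackets to commutators. The lemma follows, since the free Lie algebra on $P^\chi$ embeds
in the tensor algebra.
\end{proof}

\section{A Dynkin Operator for Operads}

The Dynkin operator projects a tensor algebra onto its primitive elements. It is expressed through
the product and the coproduct, so it descends to every quotient Hopf algebra. The goal of this
section is an operator with the same two properties for operads.

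\begin{theorem}\label{thm:dynkin}
Let $S$ be a finite set with $|S|\geq2$. There is an operator $\Theta$ on $L(S)$, defined for all
admissible $L$, with the following properties.

1) It commutes with every map of operads $\Com\circ L_1\to\Com\circ L_2$ which is the identity on
$\Com$ and carries $L_1$ into $L_2$.

2) It fixes every multiderivation.

3) Let $T\in F(P)(S)$ be a tree with $m\geq2$ vertices, decorated by $p_1,\dots,p_m$. Then
$\Theta T$ is a linear combination of iterated Schouten brackets of $p_1^+,\dots,p_m^+$ and of
$p_1^-,\dots,p_m^-$, in which each entry occurs once.
\end{theorem}

We begin with the pieces from which $\Theta$ is built. For distinct $\alpha,\beta\in S$, define
$\theta_{\alpha\beta}$ on $L(S)$, by induction on $|S|$, through the equation
\begin{equation}\label{eq:theta}
z=\sum_{A\sqcup B=S\setminus\alpha,\ \beta\in A}\theta_{\alpha\beta}(z_A)\circ_\alpha z_B .
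\end{equation}
The term with $B=\emptyset$ is $\theta_{\alpha\beta}(z)$. It is immediate that $\theta_{\alpha\beta}$
has properties 1) and 2).

\begin{lemma}\label{lem:theta}
For a tree $T=D_1\cdots D_r\,x_\alpha$ we have
$\theta_{\alpha\beta}T=[D_1,[D_2,\dots,[D_{r-1},D_r]\dots]]\,x_\alpha$ if $\beta$ lies in the support
of $D_r$, and $\theta_{\alpha\beta}T=0$ otherwise. Here the brackets are commutators.
\end{lemma}

\begin{proof}
It suffices to check that this formula satisfies~\eqref{eq:theta}. Write $T=uDv\,x_\alpha$, where
$\beta$ lies in the support of the letter $D$. The right hand side of~\eqref{eq:theta} becomes
$\sum\mathrm{ad}_{u'}(D)\,u''v\,x_\alpha$, summed over the splittings of $u$ into subwords $u'$ and
$u''$. This equals $T$, by the identity $uD=\sum\mathrm{ad}_{u'}(D)\,u''$.
\end{proof}

It is enough to study a universal case. Let $n=|S|$, and fix a \emph{type}, that is, a sequence
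$k_1,\dots,k_m\geq2$ with $\sum(k_i-1)=n-1$. Take generators $a_1,\dots,a_m$ of degree $0$, where
$a_i$ has arity $k_i$ and generates a regular representation. Let $W$ be the part of the free
operad on these generators which has inputs $S$ and is linear in each $a_i$. It has a basis of
trees with vertices $a_1,\dots,a_m$, in which the inputs of each vertex are numbered. The operators
$\theta_{\alpha\beta}$ preserve $W$.

A \emph{state at} $\alpha\in S$ consists of a choice of one \emph{free} input of each $a_i$, and a
bijection between the remaining inputs and $S\setminus\alpha$. Let $\Omega_\alpha$ be the set of
these states. A state turns each $a_i$ into a letter. A state and an ordering of the $a_i$
therefore determine a tree, and we obtain in this way exactly the trees which have all their
vertices on the path to $\alpha$. For $w\in W$ and $s\in\Omega_\alpha$, collect the coefficients of
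these trees in $w$ into a multilinear polynomial
$$w_s\in\K\langle a_1,\dots,a_m\rangle .$$

\begin{lemma}\label{lem:path}
Let $S=\{\alpha_1,\dots,\alpha_n\}$ and
$\Theta_1=\theta_{\alpha_1\alpha_2}\theta_{\alpha_2\alpha_3}\cdots\theta_{\alpha_{n-1}\alpha_n}$.
Then $\Theta_1w$ depends only on the polynomials $w_s$ with $s\in\Omega_{\alpha_n}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:theta}, the coefficient of a tree $T_1$ in $\Theta_1w$ is a linear combination of
coefficients in $w$ of certain trees $T_n$. These are the ends of sequences $T_1,\dots,T_n$ in which
$T_{j+1}$ arises from $T_j$ by permuting the letters on the path to $\alpha_j$, so that the one
containing $\alpha_{j+1}$ comes last. Let $Y_j$ be the set of vertices on the path to $\alpha_j$ in
$T_j$. Then $Y_1\subset Y_2\subset\cdots\subset Y_n$.

Suppose that a vertex lies outside $Y_n$. It is then on none of the paths that were permuted, so
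the subtree below it is the same in every $T_j$. This subtree contains some leaf $\alpha_j$, which
puts the vertex in $Y_j$, a contradiction. So all vertices of $T_n$ lie on the path to $\alpha_n$.
\end{proof}

Let $s\in\Omega_\alpha$, and let $\beta\neq\alpha$ occupy an input of $a_j$ in the state $s$. The
\emph{move} $\alpha\to\beta$ puts $\alpha$ into the free input of $a_j$, and makes the input that
held $\beta$ free. This defines a bijection $\Omega_\alpha\to\Omega_\beta$, whose inverse is the move
$\beta\to\alpha$.

Let $\Lie(m)$ be the space of multilinear Lie polynomials in $a_1,\dots,a_m$, of dimension $(m-1)!$.
Let $W_\alpha\subset W$ consist of those $w$ with $w_s\in\Lie(m)$ for all $s\in\Omega_\alpha$.

\begin{lemma}\label{lem:move}
The operator $\theta_{\alpha\beta}$ maps $W$ into $W_\alpha$. If $w\in W_\beta$, and the move
$\alpha\to\beta$ takes $s$ to $s'$, then $(\theta_{\alpha\beta}w)_s=w_{s'}$.
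\end{lemma}

\begin{proof}
Suppose that $\beta$ occupies an input of $a_j$ in $s$. Let $\lambda_j$ send a word ending in $a_j$ to
its right-normed bracket, and every other word to zero. By Lemma~\ref{lem:theta},
$(\theta_{\alpha\beta}w)_s=\lambda_j(w_s)\in\Lie(m)$. A word ending in $a_j$ represents the same tree
for $s$ as for $s'$, so $\lambda_j(w_s)=\lambda_j(w_{s'})$. Finally, $\lambda_j$ is the identity on
$\Lie(m)$, because it satisfies the analogue of~\eqref{eq:theta} and Lie polynomials are primitive.
\end{proof}

\begin{lemma}\label{lem:puzzle}
If $m\geq2$, the states fall into at most two classes under sequences of moves.
\end{lemma}

\begin{proof}
Call a state \emph{standard} if the free input of every $a_i$ is the first one. Any state can be
made standard, since a move at $a_i$ can free any occupied input of $a_i$ and does not affect the
other vertices. A standard state is a distribution of $S$ over $n$ positions. These are the pairs
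$(i,r)$ with $2\leq r\leq k_i$, and one more position $0$, which holds the leaf at which the state
is based.

Let $i\neq j$, and let $\alpha,\beta,\gamma$ occupy the positions $0$, $(i,r)$, $(j,r')$. Perform the
moves $\alpha\to\beta\to\gamma\to\alpha\to\beta$. The result is a standard state in which these three
positions hold $\beta,\gamma,\alpha$, and nothing else has changed. Since $m\geq2$, such $3$-cycles
generate the alternating group on the $n$ positions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynkin}]
Put $\alpha=\alpha_n$. A closed walk $\alpha=\beta_0\to\beta_1\to\cdots\to\beta_r=\alpha$ permutes the
states at $\alpha$ of all types at once. There are finitely many types, so these permutations form
a finite group $\Gamma$. For each $g\in\Gamma$ choose a walk that induces it, and put
$\theta_g=\theta_{\beta_0\beta_1}\cdots\theta_{\beta_{r-1}\beta_r}$. Define
$$\Theta=\Theta_1\Big(\frac1{|\Gamma|}\sum_{g\in\Gamma}\theta_g\Big)\theta_{\alpha\alpha_1}.$$
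This is an average of products of the operators $\theta$, so it has properties 1) and 2).

Consider $\Theta$ on $W$, for a type with $m\geq2$. By Lemma~\ref{lem:move}, the first operator applied
takes values in $W_\alpha$, and $(\theta_gw)_s=w_{g(s)}$ for $w\in W_\alpha$. So after averaging,
$s\mapsto w_s$ is a function $\Omega_\alpha\to\Lie(m)$ which is constant on $\Gamma$-orbits. By
Lemma~\ref{lem:puzzle} there are at most two orbits. By Lemma~\ref{lem:path}, the rank of $\Theta$ on
$W$ is therefore at most $2(m-1)!$.

On the other hand, by Lemma~\ref{lem:free}, the multilinear brackets of $a_1^\chi,\dots,a_m^\chi$ span
a subspace of $W$ of dimension $(m-1)!$ for each $\chi$. These two subspaces are independent, since
permutations of $S$ act on them by different characters. By Lemma~\ref{lem:bracket} they consist of
multiderivations, so $\Theta$ fixes them. Their sum is thus the whole image of $\Theta$ on $W$.

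This proves 3) in the universal case. The general case follows from 1) by substituting $p_i$ for
$a_i$. As usual, each $p_i$ of odd degree is first multiplied by an auxiliary odd scalar, which
only changes signs.
\end{proof}

\section{Hopf Operads of Poisson Type}

A primitively generated Hopf algebra is the enveloping algebra of its primitives. We now
introduce the objects that play the roles of Lie algebras and enveloping algebras for operads.

\begin{definition}
A \emph{Schouten collection} is a collection $P$, concentrated in arities $\geq2$, together with a
$\chi$-Lie algebra structure $[-,-]_P$ on $P^\chi$ for each $\chi\in\{+,-\}$. Its
\emph{enveloping operad} is $U(P)=F(P)/(R)$, where $R$ is spanned by the elements
$$[a,b]-[a,b]_P,\qquad a,b\in P^\chi,\quad\chi\in\{+,-\}.$$
We put $E(P)=\Com\circ U(P)$, and write $P^{\ab}$ for $P$ with the zero brackets.
\end{definition}

Write $P=P^+\oplus P^-\oplus V$, where $V$ is the sum of the remaining isotypic components. No
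structure is imposed on $V$, so $U(P)$ is the coproduct of the operads $U(P^+)$, $U(P^-)$ and $F(V)$.
By Lemma~\ref{lem:bracket}, $R$ consists of primitive multiderivations, and $E(P)$ is a Hopf operad
of Poisson type. The same lemma shows that $P(G)$ is a Schouten collection.

\begin{example}
Let $P$ be spanned by one odd element $\lambda$ of arity $2$ and degree $d$. Thus $\lambda$ is
symmetric if $d$ is odd and antisymmetric if $d$ is even. The relation $[\lambda,\lambda]=0$ is the
Jacobi identity, and $E(P)$ is the Poisson operad with a bracket of degree $d$. For $d\geq1$ this is
the homology of the little $(d+1)$-cubes operad~\cite{Cohen,GJ}. If $\lambda$ is even instead, then
$[\lambda,\lambda]$ vanishes identically and $U(P)$ is free.
\end{example}

\begin{lemma}\label{lem:prim}
The map $P\to E(P)$ is injective. In arities $\geq2$, its image consists exactly of the primitive
elements killed by all proper restrictions. In particular, $P(E(P))=P$.
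\end{lemma}

\begin{proof}
Let $P'\subset F(P)$ be spanned by $P$ and the iterated brackets of elements of $P^+$ and of $P^-$. By
Lemma~\ref{lem:free}, the identity of $P$ extends to a map of Schouten collections $P'\to P$. Its
kernel $N$ contains $R$, and $N\cap P=0$.

An element $z$ of the ideal $(R)$ is a sum of trees with one vertex decorated by $R$ and the others
by $P$. Apply Theorem~\ref{thm:dynkin} to the map $F(P\oplus R)\to F(P)$. It shows that $\Theta z$ is
a combination of elements of $R$ and of iterated brackets with one entry in $R$. So $\Theta z\in N$.
If also $z\in P$, then $z=\Theta z\in N\cap P=0$. This proves injectivity.

Now let $z\in E(P)(S)$ be primitive and killed by all proper restrictions. By part 1) of
Lemma~\ref{lem:delta}, $z\in U(P)$. By part 2), $z$ is a multiderivation. Hence $z=\Theta z$, and by
Theorem~\ref{thm:dynkin} this lies in the image of $P'$. That is the same as the image of $P$.
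\end{proof}

A Hopf operad $G$ of Poisson type has an increasing filtration by \emph{length}. Its $m$-th term is
spanned by the composites of elements of $\Com$ with at most $m$ elements of $P(G)$. This filtration is
compatible with $\Delta$ and finite in each arity. The operad $E(P^{\ab})$ is graded by length.

\begin{theorem}\label{thm:MM}
Let $G$ be a Hopf operad of Poisson type, and let $P=P(G)$. Then the natural maps
$$E(P)\longrightarrow G\qquad\text{and}\qquad E(P^{\ab})\longrightarrow\gr G$$
are isomorphisms of Hopf operads. Consequently, $E$ is an equivalence from Schouten collections to
Hopf operads of Poisson type. Moreover, $\gr U(P)\cong U(P^{\ab})$ for every Schouten collection $P$.
\end{theorem}

\begin{proof}
First we claim that $E(P^{\ab})(S)$ has no non-zero primitive element $z$ of length $m\geq2$. The proper
restrictions of such a $z$ are primitive of length $m$, so they vanish by induction on $|S|$. By
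Lemma~\ref{lem:prim}, $z$ then lies in $P$, which has length $1$. This proves the claim.

The bracket of two elements of $P^\chi$ has length at most $1$, both in $E(P)$ and in $G$. So we have
surjections of Hopf operads
$$E(P^{\ab})\longrightarrow\gr E(P)\longrightarrow\gr G .$$
Call the composite $\phi$. We show that it is injective, by induction on length. In length $0$ this
is clear. For length $1$, suppose that $\sum_Ap_A\,\mu_{S\setminus A}=c\,\mu_S$ in $G$, with
$p_A\in P(A)$. Applying the counit gives $c=0$. If $A$ were minimal with $p_A\neq0$, applying $\rho_A$
would give $p_A=0$. So all the $p_A$ vanish.

Let $z\in\ker\phi$ have length $m\geq2$. The element $\Delta z-z\otimes\mu_S-\mu_S\otimes z$ is killed
by $\phi\otimes\phi$, and both of its tensor factors have length less than $m$. So it is zero. By the
claim, $z=0$.

Both surjections are thus isomorphisms, and hence so is $E(P)\to G$. Together with
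Lemma~\ref{lem:prim} this gives the equivalence of categories, where maps of Hopf operads are taken
under $\Com$. For the last assertion, take $G=E(P)$ and note that $\gr E(P)=\Com\circ\gr U(P)$.
\end{proof}

\section{Functional Equations for Enveloping Operads}

The series of a free operad $F(Z)$ is the solution of $\ell=x+f_Z(\ell)$. To find the equation for
$U(P)$, we resolve it by free operads.

Let $\Lambda^jP^\chi$ be the $j$-th exterior power with respect to the symmetry $e$. We regard it as a
collection by placing its part of weight $i$ in arity $i+1$, with $\Sigma_{i+1}$ acting by $\chi$. Put
$$Z_0=P,\qquad Z_h=\Lambda^{h+1}P^+\oplus\Lambda^{h+1}P^-\quad(h\geq1).$$
We give $Z_h$ resolution degree $h$. It is added to the internal degree for the purpose of signs.

\begin{proposition}\label{prop:res}
There is a resolution $(F(Z),\partial)\to U(P)$, in which the linear part of $\partial$ is the
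Chevalley--Eilenberg differential. Hence, for $j\geq2$, the homology of the bar construction of
$U(P)$ on trees with $j$ vertices is $H_j(P^+)\oplus H_j(P^-)$.
\end{proposition}

\begin{proof}
The cobar construction on the Chevalley--Eilenberg coalgebra is a resolution of the Lie algebra
$P^\chi$ by a free Lie algebra $\tilde P^\chi$ on $\bigoplus_{h\geq0}\Lambda^{h+1}P^\chi$; see
Section 11.3 of~\cite{LV}. Thus $\tilde P=\tilde P^+\oplus\tilde P^-\oplus V$ is a differential graded
Schouten collection resolving $P$. Comparing universal properties gives $U(\tilde P)=F(Z)$.

We must show that $U(\tilde P)\to U(P)$ is a quasi-isomorphism. By Theorem~\ref{thm:MM}, it is enough
to prove this for $U(\tilde P^{\ab})\to U(P^{\ab})$. As a complex of collections, $\tilde P=P\oplus C$
with $C$ contractible. Extend a contraction of $C$, by zero on $P$, to a derivation of
$U(\tilde P^{\ab})$. Its commutator with $\partial$ multiplies a tree by the number of its vertices
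decorated by $C$. Since the characteristic is $0$, the homology is $U(P^{\ab})$.

The last statement holds because bar homology is the homology of the generators of a free resolution.
\end{proof}

\begin{proposition}\label{prop:eq}
Let $P$ have finite type. In the Grothendieck group of collections of finite type,
\begin{equation}\label{eq:equiv}
U(P)=X+\sum_{h\geq0}(-1)^h\,Z_h\circ U(P).
\end{equation}
In particular, define $u_\pm$ by~\eqref{eq:u} with $a_{i,d}=\dim P^+(i+1)_d$ and
$b_{i,d}=\dim P^-(i+1)_d$, and put $v=\sum\dim V(i+1)_d\,t^dz^i$. Then $f=f_{E(P)}$ satisfies
\begin{equation}\label{eq:num}
x=\sum_{i\geq0}c_i(t)\,\frac{\big(\log(1+f)\big)^{i+1}}{(i+1)!},\qquad
\sum_{i\geq0}c_i(t)z^i=\frac1{u_+}+\frac1{u_-}-1-v .
\end{equation}
\end{proposition}

\begin{proof}
Filter $F(Z)=X\oplus Z\circ F(Z)$ by the resolution degree of the root vertex. The homology of the
associated graded complex is $X\oplus Z\circ U(P)$. Taking Euler characteristics with respect to the
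resolution degree, in each arity and internal degree, gives~\eqref{eq:equiv}.

To pass to series, note that $1+f_{E(P)}=\exp f_{U(P)}$. Moreover,
$\sum_{j\geq0}(-1)^j\Lambda^jP^\chi$ has Hilbert series $1/u_\chi$, since an even element contributes a
factor $1-t^dz^i$ and an odd element a factor $(1+t^dz^i)^{-1}$.
\end{proof}

Equation~\eqref{eq:equiv} determines $U(P)(n)$ recursively as a representation of $\Sigma_n$. So it also
determines the Taylor coefficients $E(P)(n)$ of the free algebra functor, with their symmetric group
actions.

\section{Functional Equations and Operads of Spaces}

We now take $\K=\Q$ and combine the preceding results.

\begin{theorem}\label{thm:main}
Let $\O$ be a reduced operad of spaces whose rational homology $H$ has finite type.

1) There is a Schouten collection $P$, natural in $\O$, with $H^\natural\cong E(P)$ as Hopf operads.
In particular, $H\cong\Com\circ U(P)$ as collections, where $U(P)$ is determined by~\eqref{eq:equiv}.

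2) The series $f_\O$ satisfies~\eqref{eq:main} for some non-negative integers $a_{i,d}$ and $b_{i,d}$.
If the spaces $\O(n)$ are simply connected, these can be taken to vanish for $d\leq1$.

3) Conversely, let $a_{i,d}$ and $b_{i,d}$ be non-negative integers which vanish for $d\leq1$. Then the
solution of~\eqref{eq:main} is the series of a reduced operad of simply connected spaces.

Parts 1) and 2) hold equally for any reduced Hopf operad of finite type.
\end{theorem}

\begin{proof}
Part 1) follows from Proposition~\ref{prop:gr} and Theorem~\ref{thm:MM}, with $P=P(H^\natural)$.

For 2), we have to remove the term $v$ from~\eqref{eq:num}. Let $\mathfrak g$ be the free product of
$P^+$ with the free $+$-Lie algebra on a bigraded space with Hilbert series $v$. By the
Poincar\'e--Birkhoff--Witt theorem, $u_+$ is the Hilbert series of the enveloping algebra of $P^+$.
Likewise, the enveloping algebra of $\mathfrak g$ has a Hilbert series $u'_+$ of the same product form.
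This algebra is a free product, so $1/u'_+=1/u_+-v$. Replacing $u_+$ by $u'_+$ gives~\eqref{eq:main}.
If the $\O(n)$ are simply connected, then $P$ and $\mathfrak g$ lie in degrees $\geq2$.

For 3), let $P=P^+\oplus P^-$ have the given dimensions and zero brackets. By
Proposition~\ref{prop:eq}, $E(P)$ has the required series. Each $E(P)(n)$ is a simply connected
cocommutative coalgebra of finite type. For such a coalgebra $C$, let $Y(C)$ be the Sullivan
realization of a functorial cofibrant replacement of the dual algebra. Then $Y(C)$ is simply
connected, $H_*(Y(C);\Q)\cong C$ naturally, and $Y(C\otimes C')\to Y(C)\times Y(C')$ is a weak
equivalence~\cite{BG}.

The tensor product is the categorical product of cocommutative coalgebras. So $E(P)$ is a product
preserving functor on the multi-sorted algebraic theory of operads, and its composite with $Y$
preserves products up to weak equivalence. By a theorem of J.~Bergner (Theorem 1.2 and Example 3.4
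of~\cite{Berg}), such a functor is objectwise weakly equivalent to one that preserves products
strictly. The latter is an operad of simplicial sets with homology $E(P)$. Its geometric
realization is the operad we want.
\end{proof}

The structure theorem also has a consequence in which no filtration appears. For a reduced Hopf
operad $H$ and a non-empty set $S$, let $L(H)(S)$ be the common kernel of the maps
$(\rho_A\otimes\rho_B)\Delta$, over all decompositions $S=A\sqcup B$ into non-empty sets. This is the
suboperad studied by Livernet and Patras~\cite{LP}. For the associative operad it is the Lie operad.

\begin{corollary}\label{cor:syz}
Let $H$ be a reduced Hopf operad of finite type. For every $j\geq2$, the homology of the bar
construction of $L(H)$ on trees with $j$ vertices is a sum of trivial and sign representations.
\end{corollary}

\begin{proof}
The maps $(\rho_A\otimes\rho_B)\Delta$ make $H$ a connected cocommutative coalgebra in collections, with
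primitives $L(H)$. It embeds in the cofree such coalgebra $\Com\circ L(H)$, so
$1+f_H\leq\exp f_{L(H)}$ coefficientwise.

Restrict the two filtrations of Proposition~\ref{prop:gr} successively to $L(H)$. The resulting graded
operad is contained in $L(H^\natural)$, which is $U(P)$ by Lemma~\ref{lem:delta}. Since
$1+f_H=\exp f_{U(P)}$, the inequality above forces this inclusion to be an equality. The two spectral
sequences now exhibit the bar homology of $L(H)$ as a subquotient of that of $U(P)$, with the same
number of vertices. Proposition~\ref{prop:res} completes the proof.
\end{proof}

\begin{remark}
Suppose that $\O(0)$ is contractible and that $\pi_0\O(1)$ is a group, as for the framed little discs.
Then $H(1)$ is a Hopf algebra. Composition at the inputs and restriction to the single inputs make
$H(n)$ a Hopf module over $H(1)^{\otimes n}$. The coinvariants form a reduced Hopf operad $H'$, and
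$H(n)\cong H'(n)\otimes H(1)^{\otimes n}$ by the fundamental theorem on Hopf modules. So
Equation~\eqref{eq:main} still holds, with its left hand side multiplied by the Poincar\'e series of
$\O(1)$.
\end{remark}

\section{The Functions $f_n$ and the Little Cubes}

We conclude with the smallest solutions of our equation. If $P=0$, it reads $x=\log(1+f)$, and
$f=e^x-1$. Next, for $k\geq2$, define $\ell_k(x;q)$ and $\varphi_k(x;q)$ by
$$x=\sum_{j\geq0}(-q)^j\,\frac{\ell_k^{\,1+j(k-1)}}{(1+j(k-1))!},\qquad\varphi_k=e^{\ell_k}-1 .$$
By Proposition~\ref{prop:eq}, if $P$ is spanned by one odd element of arity $k$ and degree $d$, then
$U(P)$ and $E(P)$ have series $\ell_k(x;t^d)$ and $\varphi_k(x;t^d)$. These are the operads
of~\cite{HW} and~\cite{Kh} respectively.

\begin{example}\label{ex:min}
For $k=2$ we obtain
$$\varphi_2(x;q)=(1-qx)^{-1/q}-1=\sum_{n\geq1}\ \prod_{j=1}^{n-1}(1+jq)\,\frac{x^n}{n!}.$$
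At $q=2^{1-n}$ this is Minasian's function $f_n$. At $q=t^{n-1}$ it is the series of the configuration
spaces of $\R^n$~\cite{Cohen}. For $k=3$,
$$\varphi_3(x;q)=\exp\Big(\frac{\arcsin(x\sqrt q)}{\sqrt q}\Big)-1 .$$
At $q=t$ this is the series of the operad $\overline{M}_{0,n+1}(\R)$, computed in~\cite{EHKR}.

The complex moduli spaces $\overline{M}_{0,n+1}(\mathbb C)$ lie at the opposite extreme. With $q=t^2$,
their series satisfies $x=f-\big((1+f)^q-1-qf\big)/\big(q(q-1)\big)$~\cite{Getz}. In terms of
$\ell=\log(1+f)$ this reads
$$\ell=x+\sum_{n\geq3}(q+q^2+\cdots+q^{n-2})\,\frac{\ell^n}{n!},$$
which is the equation of a free operad.
\end{example}

\begin{theorem}\label{thm:min}
Let $\O$ be a reduced operad of spaces with rational homology of finite type, and suppose that not
all $\O(n)$ are rationally acyclic. Let $\O(k)$ be the first one which is not, and let
$\tilde H_d(\O(k);\Q)\neq0$. Then, coefficientwise,
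$$f_\O(x)\geq\varphi_k(x;t^d).$$
In particular, the total Betti numbers $\beta_n$ of the spaces $\O(n)$ satisfy
$\limsup\,(\beta_n/n!)^{1/n}>0$. The bound is attained whenever $d\geq2$ and either $k$ is even or
$d$ is odd.
\end{theorem}

\begin{proof}
Let $P$ be as in Theorem~\ref{thm:main}. It vanishes in arities below $k$, and
$P(k)\cong\tilde H_*(\O(k);\Q)$. Choose an irreducible summand $P_0$ of $P(k)_d$, with zero bracket.
Then $E(P_0)$ is a retract of $E(P^{\ab})$, which has series $f_\O$ by Theorem~\ref{thm:MM}.

If $P_0$ is spanned by an odd element of $P^+$ or $P^-$, the series of $E(P_0)$ is $\varphi_k(x;t^d)$.
Otherwise $U(P_0)$ is free, and its series solves $\ell=x+rq\,\ell^k/k!$ with $q=t^d$ and
$r=\dim P_0\geq1$. This solution dominates $\ell_k(x;q)$ as a series in $x$ and $q$. Indeed, it suffices
to see this for $r=1$. Then it holds because, for a symmetric generator of arity $k$ and degree $1$, the
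enveloping operad is a quotient of the free one. This proves the inequality.

The series $\ell_k(x;1)$ has non-negative coefficients, is not linear, and has an entire left inverse.
It cannot be entire, because an injective entire function has degree one. So $\ell_k(x;1)$ and
$\varphi_k(x;1)$ have finite radius of convergence, which is the statement about $\beta_n$.

Finally, an odd symmetric or antisymmetric element of arity $k$ and degree $d$ exists exactly when $k$
is even or $d$ is odd. For $d\geq2$ we then apply part 3) of Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:cubes}
If $\O(2)$ is not rationally acyclic, then $\beta_n\geq n!$ for all $n$. If $\beta_n=n!$ for all $n$,
then $H_*(\O;\Q)$ is isomorphic, as a Hopf operad, to the homology of a little cubes operad.
\end{corollary}

\begin{proof}
The inequality is the case $k=2$ of Theorem~\ref{thm:min}. Suppose that equality holds. Then $P=P_0$ in
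the proof of that theorem. This is an odd line, since otherwise $\beta_3\geq7$. Thus $\O(n)$ has
Poincar\'e polynomial $\prod_{j<n}(1+jt^d)$.

Let $d\geq1$. Then $H_0(\O)=\Com$, and a generator $\lambda$ of $H_d(\O(2))$ is primitive for degree
reasons. The space $H_d(\O(3))$ has dimension $3$. Its restriction to the three pairs of inputs is
surjective, hence injective. The failure of the Leibniz rule for $\lambda$ is killed by these
restrictions, so $\lambda$ is a multiderivation. The suboperad $G$ generated by $\Com$ and $\lambda$ is
therefore of Poisson type, and $G=E(P(G))$ by Theorem~\ref{thm:MM}. As $\lambda\in P(G)$, counting
dimensions gives $P(G)=\Q\lambda$ and $G=H_*(\O)$. This is the homology of the little $(d+1)$-cubes.

Let $d=0$. Then $\O(n)$ has $n!$ components, all rationally acyclic. Since $P(2)$ is the sign
representation, the transposition exchanges the two components of $\O(2)$. Restriction to pairs of
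inputs thus assigns a tournament to each component of $\O(n)$, compatibly with composition. Iterated
binary products realize all $n!$ linear orders. So $\pi_0\O$ is the associative operad, and $H_*(\O)$
is the homology of the little $1$-cubes.
\end{proof}

\end{document}
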